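# Supersolid phase of hardcore bosons in a triangular lattice at finite temperature: A rigorous study

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mean field, cluster mean field and Monte Carlo studies predict that hardcore bosons with nearest neighbor repulsion on the triangular lattice are supersolid at low temperature. We prove this for the full quantum model in the thermodynamic limit. For large $V/t$, and for $\mu$ in an interval above $3V-3t$ whose width stays positive as $V\to\infty$, the Gibbs state at every sufficiently low temperature $T>0$ has three-sublattice long-range order. In the same state, the block-averaged one-body density matrix is bounded below by a power of the distance. The exponent can be made arbitrarily small, and the allowed temperatures are given explicitly in terms of $\mu$. The proof uses neither a closure approximation nor spatial reflection positivity.

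## I. Introduction

A supersolid combines a spontaneous density modulation with phase coherence. Geometric frustration favors this combination, and triangular magnets now offer an experimental setting for it [1]. The basic model consists of hardcore bosons on the triangular lattice, with hopping $t$ and nearest neighbor repulsion $V$.

Its supersolid was predicted by mean field and spin wave theory [2] and observed in quantum Monte Carlo simulations [3]. Simulations at finite temperature found a Kosterlitz-Thouless (KT) transition and a three-state Potts transition [4]. The onset of the supersolid was described through defects moving in the crystal [5], and its spectra have been computed [6]. Malakar, Ray, Sinha and Angom [7] obtained the finite temperature phase diagram from mean field and cluster mean field theory. All these results rest on approximations or on extrapolation from finite systems.

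The available theorems concern one order at a time. Quantum Pirogov-Sinai theory treats insulating crystals [8]. Reflection positivity gives condensation at half filling in three dimensions, also when a density modulation is imposed externally [9]. The KT phase is established for classical rotors [10]. For the spin-1/2 XY model, recent work proves a dichotomy between exponential and slow decay [11]. Condensation at $T>0$ was recently proved for dilute hard spheres in three dimensions [12]. To our knowledge, no earlier work proves a finite temperature supersolid in the present model.

Here we prove the existence of the supersolid of Refs. [4,7] near the fillings $1/3$ and $2/3$. We use several known ideas:

- local energy bounds for dilute gases [13] and localization in Fock space [14];
- replacement of world lines in a short time slab, for which Ref. [12] is the closest precedent;
- hiding a displaced particle in local noise [15];
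- phase synchronization [16] and multiscale error correction [17].

The random-route arguments of Refs. [12,15] require three dimensions, and there is no crystal to control in either work. Our main steps are an energy bound for all defects of the crystal, including domain walls, and a two-dimensional coherence estimate.

Section II contains the model and the theorem. Section III treats the crystalline order and Sec. IV the phase coherence. We summarize in Sec. V. Two longer proofs are placed in the appendices.

## II. Model and the method

We consider

$$H=-t\sum_{\langle x,y\rangle}(a_x^\dagger a_y+\text{h.c.})+V\sum_{\langle x,y\rangle}n_xn_y-\mu\sum_xn_x,\qquad n_x\in\{0,1\},\tag{1}$$

and set $t=k_B=1$, $\beta=1/T$ and

$$\mu=3V-3+\delta .$$

In oblique coordinates the lattice is $\mathbb Z^2$ with one diagonal added. Squares, and distances in the maximum norm, refer to these coordinates. A *crystal* is a configuration in which one of the sublattices A, B, C is full and the other two are empty. Particles move in a finite square $\Lambda$, outside which the A crystal is frozen. Brackets denote the Gibbs average, and $Z=\operatorname{Tr}e^{-\beta H}$.

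**Theorem.** (a) There are positive constants $\xi_0,\delta_1,T_1,V_1$ such that, for $0\le\delta\le\delta_1$, $0<T\le T_1$ and $V\ge V_1$, every square $X$ of side $\xi_0$ satisfies

$$\sum_{x\in X}\big|\langle n_x\rangle-\mathbf 1_{\rm A}(x)\big|\le|X|/100,\tag{2}$$

uniformly in $\Lambda$.

(b) For every $\eta>0$ there is $\delta_0>0$ with the following property. Suppose

$$0<\delta<\delta_0,\qquad V\ge\delta^{-5},\qquad 0<T\le\delta/\ln^2\delta .\tag{3}$$

Then (2) holds. Moreover, the lattice can be tiled by square blocks of side at most $C(\eta)\delta^{-1/2}$ such that any two blocks $b,b'$, at distance $d\ge1$ in block units, satisfy

$$\sum_{x\in b,\;y\in b'}\langle a_x^\dagger a_y\rangle\ge\tfrac14\,d^{-\eta}\tag{4}$$

once $\Lambda$ contains a large enough neighborhood of them.

By (2), the three crystal boundary conditions give three distinct infinite-volume states. Each obeys (4). Since the $U(1)$ symmetry also imposes a power-law upper bound [18], the off-diagonal order is algebraic. The particle-hole transformation gives the same statements for $\mu=3V+3-\delta$.

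We use the world-line measure $\mathbb P$, with expectation $\mathbb E$. A $\beta$-periodic trajectory with jumps at times $s_i$ has weight $Z^{-1}e^{-\int E\,ds}\prod ds_i$, where $E$ is the diagonal part of $H$. Hölder's inequality for Schatten norms and the bound $\|e^X\|_p\le\|e^{\operatorname{Re}X}\|_p$ [19] give, for $s_i\ge0$ with $\sum s_i=\beta$,

$$\Big|\operatorname{Tr}\prod_iA_ie^{-s_iH_i}\Big|\le\prod_i\|A_i\|\,\big(\operatorname{Tr}e^{-\beta\operatorname{Re}H_i}\big)^{s_i/\beta}.\tag{5}$$

Here Re denotes the Hermitian part.

Events $E_b$ are called *$p$-rare* if $\mathbb P(\bigcap_{b\in S}E_b)\le p^{|S|}$ for every finite set $S$. A union of $k$ such families is $kp^{1/k}$-rare. It suffices to consider sets $S$ with a fixed minimal separation, at the price of replacing $p$ by a fixed power of $p$. The letters $c,C$ denote positive constants that may change from line to line.

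## III. Crystalline order

### A. Interstitials and defects

Call a triangle *marked* if it does not contain exactly one particle, and *bad* if it contains zero or three. Let $M(X)$ count the marked triangles in $X$. Let $B$ be the number of occupied bonds, meaning bonds with both ends occupied, and let $q$ be the particle number in excess of the crystal. Counting by triangles gives $B-3q=N_{\rm bad}/2$. Up to a constant, therefore,

$$H=H_0-\delta q,\qquad H_0=-\sum_{\langle x,y\rangle}(a_x^\dagger a_y+\text{h.c.})+B+\tfrac{V-1}{2}N_{\rm bad}.\tag{6}$$

A hop $x\to y$ is *soft* if no triangle at $x$ or $y$ is bad before or after it. List the neighbors of $x$ cyclically as $y,u_1,\dots,u_5$, and those of $y$ as $x,u_1,v_2,v_3,v_4,u_5$. The hop is soft exactly when the occupations alternate along both $u_1u_2u_3u_4u_5$ and $u_1v_2v_3v_4u_5$. There are two cases.

- *Type I:* $u_1,u_3,u_5$ are occupied. We charge $1/2$ to each of the bonds $xu_1$ and $xu_5$.
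- *Type II:* $u_2,u_4$ are occupied. We charge $1/2$ to each of the bonds $xu_2$ and $xu_4$.

The *slack* of an occupied bond is 1 minus its total charge. Thus the total slack equals $B$ minus the number of soft hops. A site is *costly* if it belongs to a bad triangle or to a bond with positive slack.

A particle is an *isolated interstitial* if, after its removal, no marked triangle has a vertex within distance 10 of it. It is *well isolated* if this holds with distance 20.

**Lemma 1.** Every slack is nonnegative. There is a constant $J$ such that, if a marked triangle contains no well isolated interstitial, at most $J$ soft hops produce a costly site within distance $J$ of it.

*Proof.* The degree of a particle is its number of occupied neighbors. A particle $x$ charges a bond $xz$ at most 1 through type I hops, or at most $1/2$ through a type II hop. Each occupied neighbor of $z$ at $120^\circ$ from $x$ forbids one of the two type I hops of $x$ that charge this bond. So if $z$ has a type I hop, $x$ charges at most $1/2$, and only through type II. If $z$ has a type II hop, $x$ again charges at most $1/2$. Applying this at both ends shows that the total is at most 1.

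Suppose now that a bounded number of soft hops cannot produce a costly site in a large neighborhood. We first exclude a type II hop $x\to y$. Put $z=u_2$. Zero slack on $xz$ requires that $z$ has a soft hop.

(i) Let $z$ have degree three, with neighbors $x,w,p$, where $w$ is adjacent to $u_3$. The hop $z\to u_3$ is forbidden. Zero slack on $zx$ and $zw$ then forces the other two hops of $z$ to be soft. Hence $p$ has no occupied neighbor at $120^\circ$ from $z$. After the hop $x\to y$, the particle $z$ has degree two and the neighbors of $p$ are unchanged. The bond $zp$ then has slack.

(ii) Let $z$ have a type II hop, and let $w$ be its other neighbor. After $x\to y$, the particle $z$ has degree one, so zero slack on $zw$ requires $w$ to have degree three. The hop did not change the degree of $w$. Thus case (i) applies to the original hop of $z$.

Only type I hops remain. Every occupied bond is therefore fully charged by one endpoint, whose three hops are all soft. No two such particles are adjacent, and every marked triangle contains exactly one of them. Removing them leaves a crystal. If one of them is not well isolated, move it toward a nearby one along the honeycomb lattice of empty crystal sites. The argument above applies after each hop, so the next hop is soft as well. But the two particles form a bad triangle when they become adjacent, a contradiction. ∎

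Let $\mathcal Z_j(n)$ be the set of sites that can be made costly by at most $j$ soft hops from the configuration $n$. Membership is a local condition. For a small constant $\epsilon_0$, define

$$\phi(n)=\exp\Big(-\sum_{j=0}^{J-1}\epsilon_0^{\,j+1}|\mathcal Z_j(n)|\Big).$$

A well isolated interstitial is *free* if none of its three hops changes $\phi$. A *defect* is a marked triangle that contains no free interstitial. Let $D(X)$ count the defects in $X$, with weight $V$ for the bad ones. Every soft hop either moves a free interstitial or starts at a vertex of a defect.

Writing $\phi'=\phi(n')$ and $f'=f(n')$, we define a function $W$ and a nonnegative operator $h$ by

$$W(X)=\sum_{\text{bonds in }X}\text{slack}+\sum_{\text{soft }n\to n'\text{ in }X}\Big(1-\frac{\phi'}{\phi}\Big)+\frac V4N_{\rm bad}(X),$$

$$\langle f,h(X)f\rangle=\sum_nD(X)|f|^2+\sum_{\text{soft }\{n,n'\}\text{ in }X}\phi\phi'\Big|\frac f\phi-\frac{f'}{\phi'}\Big|^2.$$

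We call the summands of the last sum Dirichlet terms. Wave functions are extended by zero to all finite modifications of the crystal, so the boundary of $\Lambda$ plays no role here.

Let $\xi$ be a large integer and $L=\ln\xi$. Tile the lattice by *cells* of side $\xi$, and write $X^+$ for the $\xi^{0.8}$-neighborhood of $X$.

**Lemma 2.** Let $\partial X$ be a layer of constant width around the boundary of $X$. Then

$$W(X)\ge cD(X)-CD(\partial X).\tag{7}$$

If $2\le\ell\le\xi$ and $X$ is a union of squares of side $\ell$, then

$$M(X)\le C|X|/\ell^2+C\ell^2L\,h(X^+).\tag{8}$$

*Proof.* We claim that near each site $z\in\mathcal Z_j$, $j\le J$, some term of $W$ is at least $c\epsilon_0^{\,j}$. This is clear for $j=0$. If a site of $\mathcal Z_{j-1}$ is nearby, it follows by induction. Otherwise a nearby hop puts $z$ into $\mathcal Z_{j-1}$ and removes no site from any $\mathcal Z_i$ with $i<j$. That hop has $\ln(\phi'/\phi)\le-\epsilon_0^{\,j}+C\epsilon_0^{\,j+1}$, which proves the claim.

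A negative term comes from a hop that removes a site from some $\mathcal Z_j$. For the least such $j$, its size is at most $C\epsilon_0^{\,j+1}$. Nearby positive terms absorb it when $\epsilon_0$ is small. Every defect is near a site of $\mathcal Z_J$, by Lemma 1 or because a hop changes $\phi$. Each positive term is used boundedly often, and (7) follows.

It suffices to prove (8) for one square of side $\ell$, with $h$ taken in a neighborhood of constant width. If this neighborhood contains a defect, use $M\le C\ell^2D$. Otherwise it contains a crystal with free interstitials, and we may assume that the square holds at least two.

Fix all but one of them. Let $g(y)$ be the value of $f$ when the remaining one is at $y$, and set $g(y)=0$ if that position is occupied or produces a defect. The effective resistance between two points of the square is $O(\ln\ell)$, and $g$ vanishes somewhere. Hence $\sum|g|^2\le C\ell^2L\sum|\nabla g|^2$. Each $|\nabla g|^2$ is either a Dirichlet term, or at most twice such a term plus $2|f(n')|^2$, where $n'$ has a defect next to the hop. Sum over the fixed particles and the choice of the moving one. Each term of $h$ is used boundedly often. ∎

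A jump is *regular* if it moves a free interstitial and leaves the set of defects unchanged. An irregular soft jump has a defect nearby on at least one side, say in $n'$. Then $|ff'|$ is bounded by a constant times the sum of $|f'|^2$ and the Dirichlet term. For a jump that is not soft, let $n'$ contain the bad triangle and use $2|ff'|\le V^{1/2}|f'|^2+V^{-1/2}|f|^2$. For $V\ge\xi^8$, the hopping operators in a cell $X$ therefore obey

$$\text{irregular hopping}\le Ch(X^+)+C\xi^{-2},\qquad\text{soft hopping}\le CM(X^+).\tag{9}$$

### B. Local free energy and stability of the solid

**Proposition 3.** Fix $\kappa>0$. There are $\lambda,C>0$ with the following property. Let $\xi$ be large, and suppose

$$0\le\delta\le2\kappa/\xi^2,\qquad T\le1/(\xi^2L),\qquad V\ge\xi^8.\tag{10}$$

Then every union $S$ of $|S|$ cells satisfies

$$\Phi(S):=T\ln\big[Z^{-1}\operatorname{Tr}e^{-\beta(H-\lambda h(S))}\big]\le CL\xi^{-2}|S|.$$

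The proof is in Appendix A. We apply the proposition as follows. Let $Y$ be a sum of time integrals of diagonal observables and of terms $a(n,n')$ attached to jumps. By the Feynman-Kac formula, $Z\,\mathbb Ee^Y$ is a time-ordered trace with $H$ replaced by $H-O_s$. Here $O_s$ has the observables on its diagonal and the entries $e^a-1$ on the jumps. If $\operatorname{Re}O_s\le\lambda h(S_s)+g(s)$, then (5) gives

$$\ln\mathbb Ee^Y\le\int\big(CL\xi^{-2}|S_s|+g(s)\big)\,ds.\tag{11}$$

This allows different time intervals in different places.

*Proof of Theorem (a).* A *contour* is a connected component of the union of the closed marked triangles. Two unmarked triangles with a common edge have their particles on the same sublattice. Each boundary component of a contour is therefore lined by one crystal. In particular, a site that disagrees with the A crystal lies on or inside a contour.

Call a cell *rough* if the $3\times3$ cells around it contain more than $\xi^{1/2}$ defects at time 0. This number is at most $\xi^{-2}\int_0^{\xi^2}D\,ds$ plus a constant times the number of nearby irregular jumps. By (9) and (11), rough cells are $\exp(-c\xi^{1/2})$-rare.

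A contour of diameter above $\xi^{2/3}$ meets only rough cells. Summing over connected sets of cells, the probability that a given site lies on or inside such a contour is $o(1)$ as $\xi\to\infty$. In a cell that is not rough, the smaller contours cover or enclose at most $C\xi+CM$ sites. Finally, $\lambda\langle h(S)\rangle\le\Phi(S)$ and (8) give $\langle M\rangle\le CL$ per cell. The expected number of wrong sites in a cell is thus $o(\xi^2)$. Fix a large $\xi=\xi_0$ and read off $\delta_1,T_1,V_1$ from (10). ∎

## IV. Phase coherence

Assume (3), and choose $\xi$ with $\kappa\le\delta\xi^2\le2\kappa$, where $\kappa$ is the absolute constant fixed in Lemma 5. Then (10) holds for small $\delta$.

The exponent $\eta$ determines an integer $K$ and a number $p$ through Proposition 8 below. After these we choose, in order, small numbers $\epsilon,\alpha,\vartheta$, a large number $\nu$, and finally a large $\xi$. An event is *rare* if these choices make it $p'$-rare with $p'$ as small as we wish.

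Blocks have side $\xi/\epsilon$, with $1/\epsilon$ an integer. Let $Q_b$ and $N_b$ be the squares of $3\times3$ and $21\times21$ blocks centered at $b$. We consider only blocks with $N_b\subset\Lambda$. *Small squares* have side $\lfloor\vartheta\xi\rfloor$.

Choose $\tau\in[\epsilon\xi^2,2\epsilon\xi^2]$ so that $\beta/4\tau$ is an even integer. Put $I=[-2\tau,2\tau]$ and $I_0=[-\tau,\tau]$. Divide $I$ dyadically into *steps* of length $u\in[\vartheta^2\xi^2,2\vartheta^2\xi^2]$, and further into *grid intervals* of length in $[\xi,2\xi]$.

### A. Typical world lines

A *walk* is a random walk with rate 1 per bond on the honeycomb lattice left empty by one of the crystals. We use the standard bound $Cs^{-1}e^{-|x-y|/\sqrt s}$ on its kernel at time $s\ge1$. We also use the lower bound $c/s$ for the kernel confined to a square of side of order $\sqrt s$, between points well inside that square.

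A walk is *insertable* in a trajectory if, at all times, the trajectory shows the corresponding crystal on every triangle with a vertex within distance 10 of the walker. Inserting it produces a *segment*, that is, a piece of the world line of an isolated interstitial. By (6), inserting a walk of duration $s$ multiplies the weight by $e^{\delta s}$ times the probability of the walk.

For a path $\gamma$, let $\mathfrak m(\gamma)$ be the sum, over starting points, of the probability that a walk comes within distance 12 of $\gamma$ at equal times. If $\gamma$ is itself a walk of duration $s$, then

$$\text{the mean of }\mathfrak m(\gamma)\text{ is at most }Cs/\ln s.\tag{12}$$

Indeed, the expected time that two walks spend this close during $[0,2s]$, summed over one starting point, is $O(s)$. After a first approach it is at least $c\ln s$.

A block $b$ is *tame* if the following conditions hold in $N_b$ during $I$, with absolute constants.

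- **(T1)** In each cell, $\int_ID\,ds$ and the number of irregular jumps are at most $C\epsilon L$.
- **(T2)** In each cell and grid interval, $\int M\,ds$ and the number of jumps are at most $\xi^{1.8}$.
- **(T3)** In each small square and step, the time average of $M$ is at most $C\vartheta L$.
- **(T4)** At each grid time, $M(N_b)\le C\epsilon^{-2}L$.
- **(T5)** Every segment of duration at most $2\xi$ has diameter at most $\xi^{3/4}$. Every segment spanning a grid interval has $\mathfrak m\le C\xi/L$.

Blocks that are not tame are rare, as we now check.

For (T1), use (9) and (11). For (T2), multiply the two quantities by $\xi^{-1.6}$ and use (8) with $\ell^2\simeq c\xi^{1.6}/L$. The right side of (11) is then $o(1)$ per cell, while the threshold is $\xi^{0.2}$. For (T3), take $Y=c(\vartheta\xi^2)^{-1}\int M\,ds$ and $\ell^2\simeq\vartheta\xi^2/L$. This gives $e^{-\vartheta^2L}$ per violation.

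For (T4), let $\tilde M$ be the count of marked triangles weighted by a cutoff that equals 1 on $N_b$ and falls to 0 over a distance $\xi$. For a grid time $s_0$,

$$\tilde M(s_0)=\xi^{-2}\int_{s_0}^{s_0+\xi^2}\tilde M\,ds-\sum_{\text{jumps in this interval}}\Big(1-\frac{s-s_0}{\xi^2}\Big)\Delta\tilde M.$$

The jump term is antisymmetric, and it is $O(1/\xi)$ for soft jumps. It therefore contributes only $O(\xi^{-2})$ times the soft hopping to $\operatorname{Re}O_s$. Equations (8), (9) and (11) bound the logarithmic moment of $c\tilde M(s_0)$ by $C\epsilon^{-2}L$ per block. A large constant in (T4) then beats the $O(\xi)$ choices of $s_0$.

For (T5), split a walk over a grid interval into about $\sqrt\xi$ equal pieces. The functional $\mathfrak m$ is subadditive. Its values on the pieces are independent, have mean at most $C\sqrt\xi/L$, and are bounded by $C(\sqrt\xi+\text{number of jumps})$. By Bernstein's inequality, a walk violates either bound in (T5) with probability at most $e^{-\xi^{0.4}}$. Delete one violating segment per block. A segment of excessive diameter can be taken to start with a jump and to end at its first violation. The deletions insert single-site operators of norm 1 in the trace, which is then at most $Z$ by (5). Summing over starting sites and times costs only a power of $\xi$.

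Near $Q_b$, for a tame block $b$, there are $O(L)$ defects at any time. One crystal therefore prevails there throughout $I$, outside contours that enclose $O(L^2)$ sites in total.

For a square $X$, an interval $I'$ and a given honeycomb, define the *blocked mass* $\mathfrak m(X,I')$. It is the sum, over starting points, of the probability that a walk stays in $X$ during $I'$ but is not insertable. If $b$ is tame, $X\subset Q_b$, the interval $I'$ consists of grid intervals, and the honeycomb is the prevailing one, then

$$\mathfrak m(X,I')\le\frac{C\xi}{L}\sum_{\text{grid intervals in }I'}\min_sM(X^+)+o(\xi^2).\tag{13}$$

To see this, note that by (T1) only $O(L)$ grid intervals contain a defect near $X$. In each of these, a walk can be blocked at the start, by its own jump, or by a jump of the trajectory. By (T2) this contributes at most $O(\xi^{1.8})$. In the other grid intervals all obstacles are free interstitials, and (T5) applies.

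**Lemma 4.** Let $S$ be a set of well separated blocks. For $b\in S$, let $\Psi_b\ge0$ be a function of $r\le4$ segments in $N_b$ that span a given interval with grid endpoints. It may also depend on the rest of the trajectory near $b$. Suppose that, for all endpoints and all choices of the rest, the integral of $\Psi_b$ over insertable walks is at most $a\xi^{-2r}$. Then

$$\mathbb E\prod_{b\in S}\Big[\mathbf 1(b\text{ tame})\sum_{\text{segments}}\Psi_b\Big]\le\big[Ca(\epsilon^{-4}L)^r\big]^{|S|}.$$

*Proof.* Delete the segments and integrate over them with their endpoints fixed. Summing over an initial point inserts the operator $\sum_{x\in N_b}a_x$, restricted to isolated interstitials and to configurations obeying (T4). Summing over a final point inserts its adjoint. The restriction is allowed because deletions only lower $M$. By Cauchy-Schwarz, this operator has squared norm at most $C\epsilon^{-4}\xi^2L$. Now apply (5). ∎

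The same proof allows $a$, $r$ and the interval to vary from block to block.

### B. Mobile interstitials

Call a cell $X$ *transparent* if $\mathfrak m(X,I)\le c_1|I|$ for one of the three honeycombs.

**Lemma 5.** For suitable absolute constants $c_1$ and $\kappa$, transparent cells are $e^{-c\epsilon}$-rare.

*Proof.* Take a set $S$ of separated cells. The event that all are transparent is invariant under time reversal. Apply Hölder's inequality to its transfer operator with the even exponent $\beta/|I|$, as in the chessboard method [20]. This bounds its probability by $(Z_*/Z)^{|I|/\beta}$. Here $Z_*$ is the weight of the trajectories in which the event occurs in every consecutive window of length $|I|$. In such a trajectory each cell of $S$ keeps the same honeycomb, since most of its central part shows the corresponding crystal at every junction.

Group the windows into periods of length between $\xi^2$ and $3\xi^2$. Let $\mathcal Y$ be the set of honeycomb sites in the central third of a cell. Over one period, the kernel confined to the cell is at least $a_0/|\mathcal Y|$ on $\mathcal Y\times\mathcal Y$, with $a_0$ absolute. For small $c_1$, insertable walks retain half of this bound for 99% of the pairs.

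At each junction, 80% of the sites then have 90% good partners both forward and backward in time. Choose such sites one after another around the time circle. There are at least $|\mathcal Y|/2$ choices each time, including the last. The insertable closed walks thus have total weight at least $e^{\delta\beta}(a_0/4)^{\beta/\xi^2}$.

Insert one closed walk in each cell of $S$. A resulting trajectory has at most $\xi^{2|S|}$ preimages. With $\kappa=\ln(4/a_0)+3$ and $\beta\ge\xi^2L$, we obtain $Z_*\le Ze^{-\beta|S|/\xi^2}$. ∎

A *carrier* of $b$ is a segment that spans $I$, starts in $b$ and stays in $Q_b$. Let $x,y$ be its positions at times $-\tau,\tau$. Let $\mathcal K(x,y)$ be the probability that a walk goes from $x$ to $y$ during $I_0$, stays in $Q_b$, and is insertable once this carrier is removed.

**Lemma 6.** Except on a rare event, $b$ has at least $cL$ carriers that stay in $b$ and satisfy $\mathcal K(x,y)\ge\alpha\xi^{-2}$.

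*Proof.* Consider the cells of $b$ that are at least ten cells from its boundary. By Lemma 5, the event that all are transparent is $e^{-c/\epsilon}$-rare. If $b$ is tame and such a cell $X$ is not transparent, (13) gives $M(X^+)\ge cL$ at some grid time, with $c$ absolute. By (T1) there are then $cL$ free interstitials in $X^+$, after reducing $c$. All but $C\epsilon L$ of them remain free for as long as they stay within distance $\xi$ of their positions at that time.

Call a segment in $b$ *fast* if it spans a dyadic interval of length $2^{-j}|I|$ and has displacement at least $2^{-j/4}\xi/40$. An interval between grid times is a union of at most two dyadic intervals of each length. By (T5), a particle that moves a distance $\xi$ while free therefore has a fast segment. Apply Lemma 4 and the kernel bound, summing over the dyadic intervals. For fixed $c'>0$, having $c'L$ fast segments in a tame block is rare, with parameter

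$$C\epsilon^{-5}\sum_j4^j\exp(-c2^{j/4}/\sqrt\epsilon).$$

Finally, apply Lemma 4 to the indicator that a carrier has $\mathcal K<\alpha\xi^{-2}$. Its integral is at most $C\alpha\xi^{-2}$. Having $c'L$ such carriers in a tame block is therefore rare, with parameter $C\alpha\epsilon^{-4}$. ∎

Now remove any collection of carriers during $I_0$. In the remaining trajectory, call a site $z$ *clear* at an interior step time of $I_0$ if the following holds in both time directions. A walk from $z$ has probability at most $\zeta$ of staying for one step in the surrounding $5\times5$ small squares without being insertable. Here $\zeta$ is a small absolute constant.

Let $U_v$ be the set of sites in the central small square of the block $v$ that are clear at time 0. Write $\mathcal K_-$ and $\mathcal K_+$ for the kernels of insertable walks in $Q_b$ over the two halves of $I_0$.

**Lemma 7.** Let $b$ be tame, and consider a removed carrier with the properties in Lemma 6. There is $\alpha'>0$, depending only on $\epsilon,\alpha,\vartheta$, such that for $v\in\{b,b+e_1,b+e_2\}$,

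$$|U_v|\ge\alpha'\xi^2,\qquad\mathcal K_-(x,z)\,\mathcal K_+(z,y)\ge\alpha'\xi^{-4}\quad\text{for all }z\in U_v.\tag{14}$$

*Proof.* By (13) and (T3), all but a fraction $C\vartheta$ of the honeycomb sites in each small square are clear. Removing carriers can only increase this fraction. From a clear site, the one-step kernel of insertable walks is at least $c/u$ on 90% of its own small square and of each adjacent one. Two clear sites in equal or adjacent small squares, two steps apart in time, are therefore joined by a kernel of at least $c/u$.

Since $\mathcal K(x,y)\ge\alpha\xi^{-2}$, a walk from $x$ is insertable during the first two steps with probability at least $c\alpha\epsilon$. The probability that it then sits at a site that is not clear, or farther than $\xi$ from $x$, is at most $C\vartheta+o(1)$. Choose $\vartheta\ll\alpha\epsilon$. From the other sites we reach $z$ through adjacent small squares, with at least $cu$ clear sites available every two steps. There are enough steps, because $\tau/u\gg1/(\epsilon\vartheta)$. This gives $\mathcal K_-(x,z)\ge\alpha\epsilon\,c^{\tau/u}/u$. The bound on $\mathcal K_+$ follows by time reversal. ∎

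### C. Independent transfers between blocks

In this subsection, constants may depend on all parameters except $\xi$.

*Tagging.* Tag each carrier independently with probability $\nu/L$. Condition on the tags and on the whole trajectory, except for the paths of the tagged carriers inside $I_0$. Changing these paths does not change which other particles are carriers. Their conditional law is therefore a product $\prod_i\mu_i$, conditioned on the absence of collisions. Here $\mu_i$ is the law of an insertable walk in $Q_b$ with the recorded endpoints, and two paths *collide* if inserting both destroys their isolation.

A tagged carrier is *useful* if it satisfies (14) with all tagged carriers removed. By Lemmas 6 and 7 and the binomial tail bound, having fewer than $c\nu$ useful carriers is rare, with $c$ absolute.

Regard the blocks as vertices of $\mathbb Z^2$. Let $e$ be one of the two edges from $b$ to $b+e_1$ and $b+e_2$. For a useful carrier $i$ of $b$, define a law $\mu_i^e$ as follows. Choose an end $v$ of $e$ by a fair coin. Choose $z$ uniformly in $U_v$. Then draw the path from $\mu_i(\cdot|z)$, the law $\mu_i$ conditioned to pass through $z$ at time 0.

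By (14), $\mu_i$ is a mixture in which each of these two laws has a weight $\pi_0>0$, independent of $\nu$ and $\xi$. Record the component of the mixture as a *label*. It follows from (14) also that $\mu_i$ and $\mu_i(\cdot|z)$ are bounded by $C\xi^2$ and $C\xi^4$ times the corresponding walk weights.

*Collision estimate.* We will attach a bounded number of auxiliary paths to each useful carrier. Each is drawn from $\mu_i$ or from $\mu_i(\cdot|z)$, where $z$ is either a fresh uniform point of $U_v$ or the midpoint of another tagged carrier. Consider two paths near $b$, actual or auxiliary, that belong to different carriers and have midpoints from different sources. We claim that the existence of such a pair that collides is rare.

A colliding pair involves $r\le4$ carriers: the two owners and at most two sources of midpoints. Their tags contribute $(\nu/L)^r$. Fix their positions at times $\pm2\tau$, and bound by $C\xi^{-2}$ each walk kernel that is not part of a colliding path. The pair is then dominated by $C\xi^{-2r}$ times the law of two independent walks with uniform starting points in $N_b$. By (12), these collide with probability at most $C/L$. Lemma 4 applies with $a=C(\nu/L)^r/L$ and gives $C/L$ per tame block. This proves the claim.

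*Enough labels.* Give each useful carrier an independent auxiliary path and label drawn from $\mu_i$. Except on a rare event, at least $c\pi_0\nu$ of these copies carry each of the two labels at $b$, and no collision of the above kind occurs near $b$. Condition on the unordered pairs formed by the actual paths and their copies. In a block without collisions, the actual member of each pair is selected by an independent fair coin. So for large $\nu$ it is rare that fewer than $K$ actual carriers have the label $e$.

Discard the copies. For each edge whose label occurs at least $K$ times, call the first $K$ such carriers *active*, ordering them by their starting points. Condition on all labels and on the paths of the inactive carriers.

*Slots.* At each block $v$, make a list of $4K$ *slots* in $U_v$. Put the midpoints of the active carriers that chose $v$ at uniformly random distinct places in the list. Fill the other places with independent uniform points. For each active carrier, draw a path from $\mu_i(\cdot|z)$ through each other slot $z$ at the two ends of its edge.

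Before collisions are excluded, this construction can equally be done in the opposite order. First draw all slots independently, and then all paths through them. Then let each active carrier choose an end of its edge by a fair coin. Finally, assign distinct slots uniformly at each block.

Call an edge *open* if it has $K$ active carriers and none of their paths collides with an inactive carrier, or with a path of another active carrier through a different slot. By the estimates above, edges that are not open are $p$-rare. Since $K\ge2$, the slots at the ends of an open edge are distinct sites.

Condition also on the slots, on the lists of paths, and on the assignments of the carriers on edges that are not open. Denote all the conditioned data by $\mathcal G$. The exclusion of collisions places no restriction on the remaining choices. Given $\mathcal G$, the configuration at time 0 therefore has the following exact description:

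> Each open edge sends $K$ particles to its ends by independent fair coins. The $m_v$ particles arriving at $v$ occupy a uniformly random subset of the available slots there. Everything else is fixed.

### D. Decay of the density matrix

Split $e^{-\beta H}$ into two equal factors, both with nonnegative entries. This gives

$$\langle a_x^\dagger a_y\rangle=\mathbb E\sum_n\sqrt{\mathbb P(n\mid n_{\beta/2})\,\mathbb P(n^{y\to x}\mid n_{\beta/2})},$$

where $n$ is the configuration at time 0, and $n^{y\to x}$ has one particle moved from $y$ to $x$. The data $\mathcal G$ determine $n_{\beta/2}$. By concavity of the geometric mean, conditioning on $\mathcal G$ instead can only lower the right side.

At a block with $s$ available slots and $m$ particles, summing over subsets and over the added site produces the factor $\sqrt{(s-m)(m+1)}\ge1$. The removed site is treated in the same way. Let $P$ be the conditional law of the numbers $m_v$. Then

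$$\sum_{x\in b,\;y\in b'}\langle a_x^\dagger a_y\rangle\ge\mathbb E\,\mathcal A,\qquad\mathcal A=\sum_m\sqrt{P(m)\,P(m+\mathbf 1_b-\mathbf 1_{b'})}.$$

Theorem (b) now follows from the next statement, which is proved in Appendix B.

**Proposition 8.** For every $\eta>0$ there are $K\ge2$ and $p>0$ with the following property. Take a finite box of $\mathbb Z^2$ that contains all sites within distance $10d$ of $b$. If the edges that are not open are $p$-rare, then $\mathbb E\,\mathcal A\ge d^{-\eta}/4$.

No independence of the open edges is assumed.

## V. Summary

We have proved that hardcore bosons on the triangular lattice have a supersolid phase at finite temperature. For large $V/t$ it includes the region

$$(t/V)^{1/5}\le\delta<\delta_0,\qquad0<T\le t\,\delta/\ln^2\delta,\qquad\mu=3V\mp(3-\delta)t.$$

There the density has long-range order, while the one-body density matrix decays algebraically. This replaces the nonzero superfluid order parameter of cluster mean field theory [7] by a statement that holds for the exact Gibbs state. The crystalline order persists up to a temperature of order $t$, independent of $\delta$ and $V$.

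We have not estimated $\delta_0$ numerically. The proof does not reach half filling, and it does not determine the transition temperatures, the order in which the two symmetries are restored, or the collective modes.

## Appendix A: Proof of the local free energy bound

Take $\lambda<1$, and let $\Gamma$ be the Gibbs state of $H-\lambda h(S)$. Its matrix elements are nonnegative. We erase the marked triangles near $S$ and use the resulting state as a trial state for $H$. Let $S'$ be the 40-cell neighborhood of $S$.

### 1. The region to be erased

Put $U=\xi^{0.8}$. Given a configuration $n$, declare cells *hot* independently. A cell is certainly hot if the $5\times5$ cells around it contain a bad triangle. Otherwise it is hot with probability $\sin^2(\pi w/2)$. Here $w$ is $D/U-1$ truncated to $[0,1]$, and $D$ refers to the $3\times3$ cells around it.

Let $\Omega$ consist of $S$ and of all hot cells reached from $S$ through hot cells, by steps of at most ten cells. Denote its law by $P(\Omega|n)$.

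Fix a large integer $k$ and an index $j\in\{0,\dots,k-1\}$. The *core* is the set of points within distance $r_j=(3+j/k)\xi$ of $\Omega$. The *collar* is the set of points whose distance from $\Omega$ differs from $r_j$ by at most $\xi/k$. Let $D_\Omega$ be the value of $D$ within distance $2.5\xi$ of $\Omega$. The construction has three consequences.

- Collar cells are not hot. Each has at most $2U$ defects and no bad triangle.
- $D_\Omega\ge D(S)$ and $D_\Omega\ge cU|\Omega\setminus S|$.
- Call a contour *large* if its diameter exceeds $\xi^{0.9}$. It meets only hot cells, so it lies in $\Omega$ if it comes within five cells of $\Omega$.

Choose a function $\theta$ that equals $\pi/2$ within distance $\xi/4k$ of the core and vanishes beyond distance $\xi/2k$. By mollification we may assume $|\nabla\theta|^2+|\nabla^2\theta|\le Ck^2/\xi^2$.

Erase all contours that meet the core, together with everything enclosed by the small ones among them. Erase each remaining isolated interstitial at $x$ independently with probability $\sin^2\theta(x)$.

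A small contour is erased by overwriting it with the crystal outside it. To erase the large ones, translate each component of their complement by $0$ or $\pm e_1$, starting from the outside, so that the crystals match. All surviving marked triangles are at distance at least $\xi$ from these contours. The translations therefore cause no overlaps and preserve the boundary condition.

Record $\Omega$ and the erased triangles with their occupations. This record and the new configuration determine $n$. Taking square roots of all probabilities thus defines an isometry into the tensor product of a record space with the original Hilbert space. Let $\Gamma_1$ and $\Gamma_2$ be the two marginals of the image of $\Gamma$. Their entropies obey $\mathcal S(\Gamma)\le\mathcal S(\Gamma_1)+\mathcal S(\Gamma_2)$.

### 2. Energy

Since all matrix elements are nonnegative,

$$\langle H_0\rangle_\Gamma-\langle H_0\rangle_{\Gamma_2}\ge\langle\text{diagonal energy erased}\rangle-\sum_{n\to n'}\Gamma(n,n')(1-o),\tag{A1}$$

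where

$$o=\sum_\Omega\sqrt{P(\Omega|n)P(\Omega|n')}\;o_\Omega .$$

We may take $o_\Omega=1$ for hops outside the core and collar. We take $o_\Omega=\cos\theta(x)\cos\theta(y)$ for a hop of an interstitial that is free before or after the hop and is not enclosed by an erased small contour. We take $o_\Omega=0$ for all other hops. There are three kinds of contribution.

*Hops that are not soft.* Couple the hot cells for $n$ and $n'$ by common random numbers. A cell whose probability changes is certainly hot on one side, because of a bad triangle at the hop. If the two sets $\Omega$ differ, consider the first differing cell on a chain from $S$. It shows that this bad triangle is counted in $D_\Omega$ on one side. The same is true if the sets agree and the hop lies in the core or collar.

Hence $1-o\le\rho(n)+\rho(n')$, where $\rho$ is the probability that a bad triangle at the hop is counted in $D_\Omega$. Both terms are at most the probability that $\Omega$ comes within 20 cells of the hop, which is the same for $n$ and $n'$. On the term $\rho(n)$, use

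$$2\Gamma(n,n')\le V^{1/2}\Gamma(n,n)+V^{-1/2}\Gamma(n',n').$$

These hops then cost at most $CV^{-1/2}\langle D_\Omega+\xi^2|\Omega|\rangle$.

*Changes of $\Omega$ under soft hops.* A soft hop changes boundedly many of the numbers $w$, each by $O(1/U)$. So $1-\sum_\Omega\sqrt{P(\Omega|n)P(\Omega|n')}$ is at most $CU^{-2}$ times the probability that $\Omega$ comes within 20 cells. It vanishes unless there are at least $U/2$ defects nearby. With $O(\xi^2)$ hops per cell, the total cost is at most

$$C\big\langle\xi^{0.4}|\Omega\setminus S|+\xi^{-0.4}D(S')\big\rangle.$$

*The remaining soft terms.* Abbreviate $P=P(\Omega|n)$ and $P'=P(\Omega|n')$. We use

$$2\Gamma(n,n')\sqrt{PP'}\le\Gamma(n,n)P\,\phi'/\phi+\Gamma(n',n')P'\,\phi/\phi'.$$

For hops in $S$ we have $o=0$, and we keep the exact remainder, which is the Dirichlet part of $h(S)$. What is left is diagonal, and it vanishes outside the core and collar.

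In the core, (7) gives the gain $cD_\Omega$, up to $O(1)$ per defect in or next to the collar. A free interstitial at $x$ in the collar contributes either zero or

$$3\sin^2\theta(x)-\sum_y\big[1-\cos\theta(x)\cos\theta(y)\big]=\cos\theta(x)\sum_y\big[\cos\theta(y)-\cos\theta(x)\big].$$

This is at least $-Ck^2/\xi^2$, because the three hop vectors sum to zero. All other collar terms are $O(1)$ per defect. Averaging over $j$ reduces the total cost of the collar defects to $(C/k)\langle U|\Omega\setminus S|+D(S')\rangle$.

### 3. Entropy and conclusion

The chemical potential term costs at most $C\langle\xi^{-2}M(S')+|\Omega\setminus S|\rangle$.

Give each record the cost $3L$ per erased triangle in $S'$, plus $C\xi^2$ per cell of $\Omega\setminus S$. The sum of $e^{-\text{cost}}$ over all records is at most $e^{C|S|}$. The Gibbs inequality and (10) then give

$$T\mathcal S(\Gamma_1)\le C\big\langle\xi^{-2}M(S')+|\Omega\setminus S|\big\rangle+C\xi^{-2}|S|.$$

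Take $k$ large and then $\xi$ large. Half of the gain $cD_\Omega$ absorbs $CV^{-1/2}D_\Omega$ and every error proportional to $|\Omega\setminus S|$. Bound $M(S')$ by (8), with $\ell^2$ a small multiple of $\xi^2/L$, and enlarge $S'$ by one layer of cells. For any prescribed $\epsilon'>0$, the average over $j$ then satisfies

$$\langle H\rangle_\Gamma-\langle H\rangle_{\Gamma_2}-T\mathcal S(\Gamma_1)\ge c_2\langle h(S)\rangle_\Gamma-\epsilon'\langle h(S')\rangle_\Gamma-CL\xi^{-2}|S|,$$

where $c_2\in(0,1)$ does not depend on $\epsilon'$.

Set $\lambda=c_2/2$. The variational principle for $H$, with trial state $\Gamma_2$, gives

$$\Phi(S)\le CL\xi^{-2}|S|+\epsilon'\langle h(S')\rangle_\Gamma-\lambda\langle h(S)\rangle_\Gamma.$$

The variational principle for $H-\lambda h(S')$, with trial state $\Gamma$, gives

$$\lambda\langle h(S')\rangle_\Gamma\le\Phi(S')+\lambda\langle h(S)\rangle_\Gamma,$$

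where we used $\Phi(S)\ge0$. For $\epsilon'\le\lambda$ it follows that

$$\Phi(S)\le CL\xi^{-2}|S|+(\epsilon'/\lambda)\Phi(S').$$

The ratio $|S'|/|S|$ is bounded by an absolute constant, and $\sup_S\Phi(S)/|S|$ is finite. Taking $\epsilon'$ small and passing to the supremum proves Proposition 3. ∎

## Appendix B: Overlap of shifted charge distributions

The notation is local to this appendix. The quantity $\mathcal A$ is a fidelity correlator of the kind studied for charge-conserving noise [21]. We bound it through a purification, following the idea behind Uhlmann's theorem [22].

### 1. Fourier transform

Orient the edges. Let $Z_e$ be the number of particles that the edge $e$ sends to its head. Let $f\in\ell^2(\mathbb Z^{\rm edges})$ be the square root of the law of $Z$. Under $|\hat f|^2$, the Fourier variables $\theta_e\in[-\frac12,\frac12]$ are independent and symmetric. On open edges they tend to zero in probability as $K\to\infty$, because the square root of the binomial law becomes invariant in norm under a unit shift.

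Let $Y$ be the sum of $\theta$ along a path from $b$ to $b'$, plus any function of the plaquette curls $d\theta$ modulo 1. Multiplication by $e^{2\pi iY}$ is unitary, and it shifts the divergence of $Z$ by a unit charge at $b$ and the opposite charge at $b'$. Cauchy-Schwarz in each charge sector gives

$$\mathcal A\ge\big|\mathbb E_0\,e^{2\pi iY}\big|.\tag{B1}$$

Here $\mathbb E_0$ and $\mathbb P_0$ refer to $\theta$, with the set of open edges fixed.

### 2. Coarse graining

Fix a small $s$, then a large integer $R_0$, and then a small $p$. Choose $K$ so that $\mathbb P_0(|\theta_e|>s)\le p$ on open edges. Put $R_k=2^kR_0$, $\ell_0=1$ and $\ell_{k+1}=R_k^4\ell_k$. Level $k$ is the lattice $\ell_k\mathbb Z^2$, with distances measured in units of $\ell_k$. Ties in rounding are resolved toward zero.

At each level we construct an edge field $\theta_k$ and a plaquette field $c_k\equiv d\theta_k\pmod1$, with $|c_k|\le\sqrt{R_k}$. The field $c_k$ depends only on $d\theta$ modulo 1. The same is true of the difference between $\theta_k$ and the sum of $\theta$ along the corresponding edge.

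For the analysis we also construct an edge field $\zeta_k$, a site field $\psi_k$ and a set $F_k$ of *failures*, with the following properties.

1. On edges and plaquettes with no vertex in $F_k$, we have $\theta_k\equiv\zeta_k+\nabla\psi_k\pmod1$ and $c_k=d\zeta_k$.
2. All objects at a site depend only on the original angles within distance 30. Under $\theta\to-\theta$, the fields change sign and $F_k$ is unchanged.
3. $\mathbb E_0e^{\langle g,\zeta_k\rangle}\le e^{s_k^2\|g\|^2/2}$ for all $g$, with $s_k\le2s$.
4. $\mathbb E\prod_{z\in X}\mathbb P_0(z\in F_k)\le R_k^{-100|X|}$ whenever the sites of $X$ are more than 70 apart.

At level 0, let $\theta_0=\theta$ and $\psi_0=0$. Let $c_0$ be $d\theta$ minus the nearest integer, and let $\zeta_0=\theta\,\mathbf 1(|\theta|\le s)$. Let $F_0$ consist of the endpoints of the edges with $|\theta|>s$. The four properties hold for small $p$.

At any level, let $j_k$ be $\theta_k-\zeta_k-\nabla\psi_k$ minus the nearest integer. Put $v_k=d(\zeta_k+j_k)-c_k$, which is integer valued. Both fields vanish away from the failures.

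We now pass from level $k$ to level $k+1$. Drop the index $k$ and put $M=R^4$.

*Removing vortices.* The function

$$\chi(z)=\Big[1-\frac{\ln(1+|z|/R)}{\ln(1+R)}\Big]_+$$

vanishes for $|z|\ge R^2$. It satisfies $|\nabla\chi|\le C/R$ and $\|\nabla\chi\|^2\le C/\ln R$.

Call a plaquette $z$ a *leader* if $|\chi*c|(z)>1/2$ and $z$ maximizes $|\chi*c|$ within distance $3R^2$, with ties broken lexicographically. Obtain $\hat c$ from $c$ by subtracting, at each leader, the integer nearest to $\chi*c$.

Call a site of the next level *sound* if, within distance $10M$ of it, the failures have diameter at most 70, $|\zeta|\le\sqrt R$, and $|\chi*d\zeta|\le1/20$. By property 3, each of the last two inequalities fails at a given place with $\mathbb P_0$-probability at most $R^{-1000}$, provided $s$ is small.

Suppose a sound site has a failure $w$ within distance $6M$. The cluster of failures at $w$ is then at distance at least $3M$ from all others, and $\sum|v|\le C\sqrt R$ on it. If $q$ is the sum of $v$ over the cluster, then

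$$|\chi*c\,(z)+q\chi(z-w)|\le1/10$$

within distance $8M$ of the sound site. If $q=0$, there is no leader in this region. Otherwise there is exactly one leader $z$. It lies within distance $R^2+1$ of $w$, and its integer is $-q$.

The corrected cluster $v-q\mathbf 1_z$ is neutral. It therefore equals $dm$ for an integer edge field $m$, supported within distance $2R^2$ of $w$, with $\sum|m|\le CR^{5/2}$. We choose $m$ by moving each charge along a prescribed path, so that $m$ is odd in $\theta$. Let $a$ be the sum of $j-m$ over all such clusters. Within distance $5M$ of any sound site,

$$\theta\equiv\zeta+a+\nabla\psi\pmod1,\qquad\hat c=d(\zeta+a).\tag{B2}$$

*Averaging.* To each site $X$ of the next level, attach the $M\times M$ square with lower left corner $X$. Let $g_X$ be a unit flow in this square from $X$ to the uniform distribution. For an edge $E=(X,X')$ of the next level, let $[E]$ be the straight path, and let $q_E$ be the average of its $M^2$ translates by the points of the square.

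The flow $g_X+q_E-g_{X'}-[E]$ has no sources. It is thus the boundary $\partial u_E$ of a plaquette function supported in the rectangle formed by the two squares, where $\langle\partial u,\zeta\rangle=\langle u,d\zeta\rangle$. Define

$$\theta_{k+1}(E)=\langle[E],\theta\rangle+\langle u_E,\hat c\rangle,$$

$$\zeta_{k+1}(E)=\langle q_E,\zeta+a\rangle,\qquad\psi_{k+1}(X)=\psi(X)-\langle g_X,\zeta+a\rangle.$$

For a plaquette of the next level, let $c_{k+1}$ be the sum of $\hat c$ inside it plus the oriented sum of $\langle u_E,\hat c\rangle$ around it. If the modulus of this number exceeds $\sqrt{R_{k+1}}$, subtract the nearest integer. Let $F_{k+1}$ consist of the unsound sites and the endpoints of the edges with $|\zeta_{k+1}|>\sqrt{R_{k+1}}/4$.

Property 1 follows from (B2). Property 2 holds because the construction is odd and has range at most $21M$.

For property 3, the Schur test gives $\|\sum_Eg(E)q_E\|\le\|g\|$. The variables $\langle q_E,a\rangle$ are symmetric, have a finite range of dependence, and are bounded by $CR^{5/2}/M\le C/R$. Hoeffding's and Hölder's inequalities give $s_{k+1}\le s_k+C/R_k$. These increments sum to less than $s$ when $R_0$ is large.

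For property 4, conditional independence gives

$$\mathbb P_0(X\in F_{k+1})\le\sum_{z,z'}\mathbb P_0(z\in F_k)\,\mathbb P_0(z'\in F_k)+CM^2R^{-1000}.$$

The sum runs over the pairs within distance $10M$ of $X$ that are more than 70 apart. Multiply over separated sites $X$ and average. The result is at most $CR^{16-200}+CR^{-992}\le(2R)^{-100}$ per site. This completes the induction.

### 3. Joining the scales

We may assume that $b'$ lies a horizontal distance $d$ to the right of $b$. Let $k$ be the largest level with $\ell_k\le10^{-4}d$, or $k=0$ if there is none. Put $x_0=b$. For $1\le i\le k$, let $x_i$ be the level-$i$ site nearest to $b+1000\ell_ie_1$. Define sites $y_i$ to the left of $b'$ in the same way.

For $i<k$, take a path $\gamma$ from $x_i$ to $x_{i+1}$ at level $i$. Take also a unit flow $f_i$ from $x_i$ to the uniform distribution on the square attached to $x_{i+1}$. By averaging nearly straight paths, we can arrange

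$$|f_i(e)|\le\frac{C}{1+\operatorname{dist}(e,x_i)},$$

with both $\gamma$ and $f_i$ in a rectangle of size $CR_i^4$ to the right of $x_i$. Write $g=g_{x_{i+1}}$ and $f_i-g-\gamma=\partial u$. Modulo 1,

$$\begin{aligned}\langle\gamma,\theta_i\rangle+\langle u,c_i\rangle\equiv{}&\psi_{i+1}(x_{i+1})-\psi_i(x_i)+\langle f_i,\zeta_i\rangle\\&+\big[\langle f_i-g,j_i\rangle-\langle u,v_i\rangle+\langle g,a_i\rangle\big].\end{aligned}\tag{B3}$$

Use the same construction for the sites $y_i$, with the opposite sign. Join $x_k$ to $y_k$ at level $k$ by a unit flow in a rectangle between them that decays in the same way away from both ends. For this last flow the terms with $g$ are absent.

Let $Y$ be the sum of all the left sides. It has the form required in (B1), and on the right the fields $\psi_i$ cancel.

The bracket in (B3) vanishes unless a failure of level $i$ lies near the corresponding rectangle. By property 4, the total probability of such failures is at most $C\sum_iR_i^{8-100}$. With probability at least $1/2$ over the open edges, their $\mathbb P_0$-probability is therefore at most $s^2$. Fix such a set of open edges.

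Group the individual edge and plaquette terms by their distance from $\{b,b'\}$ in the original lattice. Use the shells $[0,10)$, $[10,20)$, $[20,40)$, and so on. This writes $Y\equiv X_1+\dots+X_N$ with $N\le\log_2d+C$.

Each term of level $i\ge1$ lies at distance at least $900\ell_i$ from $\{b,b'\}$, and each term containing $a_i$ lies at distance at least $900\ell_{i+1}$. By property 2, families of the $X_n$ that are separated by a shell are independent. The squared norm of the flows $f_i$ in any one shell is bounded by an absolute constant. By property 3, the variables $W_n=e^{2\pi iX_n}-1$ therefore satisfy $\mathbb E_0|W_n|^2\le w^2$, where $w=Cs$.

Let $z_n=\mathbb E_0\prod_{l\le n}(1+W_l)$, with $z_0=z_{-1}=1$. Expanding from the last factor gives

$$z_n=\sum_{m=0}^nz_{n-m-1}\,\mathbb E_0\big[W_n\cdots W_{n-m+1}\big].$$

Cauchy-Schwarz between the even and odd factors bounds the last expectation by $w^m$. For $w\le1/8$, induction yields $|z_n/z_{n-1}-1|\le4w$. Consequently

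$$\big|\mathbb E_0e^{2\pi iY}\big|\ge(1-4w)^N\ge\tfrac12d^{-\eta}$$

when $s$ is small enough. Together with (B1), this proves Proposition 8. ∎
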